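\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{teo}{Theorem}[section]
\newtheorem*{teoA}{Theorem A}
\newtheorem*{teoB}{Theorem B}
\newtheorem*{teoC}{Theorem C}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{lemma}[teo]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[teo]{Remark}
\newtheorem{say}[teo]{}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Cliff}{\operatorname{Cliff}}
\newcommand{\gon}{\operatorname{gon}}
\newcommand{\tr}{\operatorname{tr}}
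\newcommand{\Res}{\operatorname{Res}}

\begin{document}

\title[The Prym--Torelli problem in arbitrary degree]{On the generic Torelli problem for Prym varieties of coverings of arbitrary degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{14H40; 14C34; 14H30; 14H60}

\begin{abstract}
We study Prym varieties of finite coverings of curves of genus at least $9$, with no restriction on the degree. For every topological type of covering we prove that the Prym map is generically finite and that the Prym variety of a very general covering determines the base curve. This follows from a variational Torelli theorem for unitary local systems of arbitrary rank. Under an explicit condition, which holds for instance when the Clifford index of the covering curve is at least twice the degree, a second order computation recovers the monodromy representation as well. As a consequence, the Prym map is generically injective on the Hurwitz space of simple coverings, for every degree and every positive number of branch points.
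\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\begin{say}
Let $f:X\to C$ be a covering of degree $d\geq 2$ between smooth connected complex projective curves, and let $g$ be the genus of $C$. The Prym variety $P(f)$ is the identity component of the kernel of the norm map $JX\to JC$, polarized by the restriction of the theta divisor. The coverings of a fixed topological type form a Hurwitz space $\HH$, and $f\mapsto P(f)$ is the \emph{Prym map} of $\HH$. The generic Torelli problem asks whether this map is generically injective.

For \'etale double coverings the answer is positive when $g\geq 7$, by the theorem of Friedman and Smith \cite{fs}; see also Kanev \cite{kanev}. Ramified double coverings were treated by Marcucci and Pirola \cite{mp}, and Naranjo and Ortega \cite{no} proved injectivity when there are at least six branch points. Lange and Ortega \cite{lo} showed that the Prym maps of cyclic coverings are generically finite in most cases. Recently Bor\'owka and Shatsila \cite{bs} proved generic injectivity for \'etale cyclic coverings with $g\geq 7$.

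For arbitrary monodromy groups the closest work is that of Landesman, Litt and Sawin \cite{lls}. They reconstruct a local system of rank $r$ on a general curve from the derivative of the period map of its cohomology along Schiffer variations. Their method relies on the global generation of certain vector bundles, and requires the genus to grow with the rank: their main theorems assume $g\geq 2r+2$ in the unramified case and $g>\max\{2r+1,r^2\}$ in general. For a covering with monodromy group $\mathfrak S_d$ the relevant rank is $d-1$, so in each genus only finitely many degrees are reached.
\end{say}

\begin{say}
The results of this paper hold under a bound on the genus which does not depend on the covering. The first one requires no other assumption. In its statement each of the two coverings is separately required to lie outside a fixed countable union of proper subvarieties; no condition is imposed on the pair.
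\end{say}

\begin{teoA}[See Theorem \ref{base}]
Let $f:X\to C$ and $f':X'\to C'$ be very general members of two Hurwitz spaces with base genera at least $9$. If $P(f)$ and $P(f')$ are isogenous, then $C\cong C'$. Moreover the Prym map of every Hurwitz space with base genus at least $9$ is generically finite.
\end{teoA}

\begin{say}
Theorem A comes from a more general fact (Theorem \ref{variational}): a very general curve of genus at least $9$ is determined by the infinitesimal variation of Hodge structure of \emph{any} unitary local system on it, of any rank and with any set of punctures. We do not try to recognize the Schiffer variations among all the tangent vectors, and we do not use global generation. We only show that a tangent vector of small rank defines an unstable vector bundle of rank two on $C$. The destabilizing quotients then give a nonconstant map from $C'$ to $JC$.

Once the base curve is known, we recover the covering by differentiating the period map a second time. Two coverings of the same curve are called \emph{Gassmann equivalent} if their monodromy actions on a fibre give isomorphic linear representations. Such coverings always have isogenous Prym varieties. We prove the converse under an open condition $(*)$ on the covering, which is stated in \ref{star}. It holds if $\Cliff(X)\geq 2d-1$.
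\end{say}

\begin{teoB}[See Theorem \ref{gassmann} and Corollary \ref{iff}]
Let $f$ and $f'$ be very general members of two Hurwitz spaces with base genera at least $9$, each of which contains a covering satisfying $(*)$. Then $P(f)$ and $P(f')$ are isogenous if and only if there is an isomorphism of the base curves under which $f$ and $f'$ are Gassmann equivalent.
\end{teoB}

We call a covering \emph{simple} if its monodromy group is $\mathfrak S_d$ and the monodromy around each branch point is a transposition. We verify $(*)$ for these coverings and obtain the generic Torelli theorem in every degree.

\begin{teoC}[See Theorem \ref{simple}]
Let $g\geq 9$, let $d\geq 2$ and let $n\geq 2$ be even. The Prym map is generically injective on the Hurwitz space of simple coverings of degree $d$ of curves of genus $g$ with $n$ branch points. A very general such covering is even determined, within this space, by the isogeny class of its Prym variety.
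\end{teoC}

\begin{say}
Theorems A and B need some bound on the genus: for \'etale double coverings the Prym map has positive dimensional fibres if $g\leq 5$ and has degree $27$ if $g=6$ \cite{ds}. We do not know whether $9$ can be replaced by $7$. For Hurwitz spaces on which $(*)$ fails identically we prove only Theorem A, and we leave generic injectivity open.
\end{say}

\begin{say}
The main external ingredient is the bound of Feyzbakhsh and Li \cite{fl} for the number of sections of a semistable bundle on a curve in a K3 surface. The relation between the rank of a deformation and the divisors supporting it goes back to Griffiths \cite{griffiths}. For trivial coefficients it has been studied by means of the associated rank two bundle in \cite{bgn,cfp}. The second order step uses the computation of the second fundamental form of the Torelli map by Colombo, Pirola and Tortora \cite{cpt}, and its description by Colombo, Frediani and Ghigi \cite{cfg} in terms of a form on the square of the curve. The idea of reading off a local system from Schiffer variations is taken from \cite{lls}, and the passage from variational to generic Torelli theorems is a well known principle \cite{cdt}.
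\end{say}

\section{Notation and preliminary results}

\begin{say}\label{hurwitz}
{\bf Hurwitz spaces.}
By a Hurwitz space we mean the irreducible variety $\HH$ of isomorphism classes of connected coverings $f:X\to C$ of a fixed topological type, with $d=\deg f\geq 2$ and $g=g(C)\geq 2$. Both $C$ and the reduced branch divisor $D$ vary. When we need a universal family we tacitly replace the corresponding stack by a finite \'etale cover which is a smooth variety. Deforming $f$ in $\HH$ is the same as deforming $(C,D)$, so the tangent space to $\HH$ at $f$ is $H^1(C,T_C(-D))$.
\end{say}

\begin{say}\label{unitary}
{\bf Unitary local systems.}
Let $D$ be a reduced divisor on $C$, possibly empty, let $j:C\setminus D\hookrightarrow C$ be the inclusion, and let $V$ be a unitary local system of rank $r\geq 1$ on $C\setminus D$. The bundle $V\otimes\OO$ has two natural extensions $E\subset \hat E$ to $C$. If $z$ is a coordinate centred at $p\in D$, there are an orthonormal multivalued flat frame $e_1,\dots,e_r$ and numbers $\alpha_i\in[0,1)$ such that the sections $z^{\alpha_i}e_i$ are single valued. These sections form a frame of $E$. A frame of $\hat E$ is given by $z^{\alpha_i-1}e_i$ for $\alpha_i>0$ and by $e_i$ for $\alpha_i=0$. Thus $\hat E(-D)\subset E$. Set
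\[
\beta_p:=\sum_i\alpha_i,\qquad \hat\beta_p:=\sum_{\alpha_i>0}(1-\alpha_i),\qquad
\beta:=\sum_{p\in D}\beta_p,\qquad \hat\beta:=\sum_{p\in D}\hat\beta_p .
\]
Then $\deg E=-\beta$ and $\deg\hat E=\hat\beta$.

By \cite{zucker} the space $H^1(C,j_*V)$ has a complex Hodge structure of weight one, with
\[
H^{1,0}=H^0(C,K_C\otimes\hat E),\qquad H^{0,1}=H^1(C,E).
\]
If $(C,D)$ moves and the monodromy is kept fixed, we get a variation of Hodge structure. The differential of its period map is the map
\[
\theta:H^1(C,T_C(-D))\longrightarrow\Hom(H^{1,0},H^{0,1})
\]
given by cup product followed by the inclusion $\hat E(-D)\subset E$; see \cite[\S 5]{ll}. We say that $(C,D,V)$ and $(C',D',V')$ have \emph{isomorphic infinitesimal variations} if there are linear isomorphisms between their spaces $H^{1,0}$ and between their spaces $H^{0,1}$ which identify $\im\theta$ with $\im\theta'$.

If $f$ is a covering of degree $d$ with branch divisor $D$, the trace zero part of $f_*\C$ is a unitary local system $V_f$ of rank $d-1$ on $C\setminus D$, and $H^1(P(f),\C)=H^1(C,j_*V_f)$.
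\end{say}

\begin{say}\label{schiffer}
{\bf Schiffer variations.}
Let $x\in C\setminus D$ and let $z$ be a coordinate centred at $x$. The Schiffer variation $\xi_x\in H^1(C,T_C(-D))$ is the class of the vector field $z^{-1}\partial/\partial z$, regarded as a \v{C}ech cocycle on a punctured disc around $x$. The corresponding first order deformation is obtained by gluing a disc with coordinate $w$ to the trivial deformation of $C\setminus\{x\}$ by the rule $w=z+\eps/z$, where $\eps^2=0$.

A change of coordinate multiplies $\xi_x$ by a nonzero constant. Intrinsically, we have an algebraic map $v\mapsto\xi_v$, linear on the fibres, from the total space of $T_C^{\otimes 2}$ over $C\setminus D$ to $H^1(C,T_C(-D))$. Under Serre duality $\xi_x$ is evaluation at $x$, so the Schiffer variations span $H^1(C,T_C(-D))$. The map $\theta(\xi_x)$ kills the sections that vanish at $x$. Hence
\begin{equation}\label{rankschiffer}
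\rank\theta(\xi_x)\leq r.
\end{equation}
\end{say}

\begin{say}\label{eta}
{\bf The form $\hat\eta$.}
Let $X$ be a curve of genus at least $4$ and let $z$ be a coordinate centred at $p\in X$. There is a unique form $\eta_p\in H^0(X,K_X(2p))$ which has polar part $dz/z^2$ and whose class in $H^1(X,\C)$ is of type $(0,1)$. By \cite[\S 3]{cfg} these forms are the restrictions of a symmetric holomorphic section $\hat\eta$ of $K_{X\times X}(2\Delta)$, where $\Delta$ is the diagonal. Near $\Delta$ we therefore have
\begin{equation}\label{polar}
\hat\eta=\Bigl(\frac{1}{(z_1-z_2)^2}+\text{holomorphic}\Bigr)\,dz_1\,dz_2 .
\end{equation}
The next lemma is a version of Schiffer's variational formula. It underlies the expression for the second fundamental form in \cite[Thm.~3.1]{cpt} and \cite{cfg}. We include the short proof.
\end{say}

\begin{lemma}\label{variation}
Let $X_\eps$ be the first order deformation obtained by the gluing of \ref{schiffer} at distinct points $p_1,\dots,p_d$. Let $\om\in H^0(X,K_X)$, and write $\om=h_i(z)dz$ near $p_i$. Let $\om_\eps$ be the unique relative holomorphic form on $X_\eps$ which extends $\om$ and whose Gauss--Manin derivative is of type $(0,1)$. Then on $X\setminus\{p_1,\dots,p_d\}$
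\[
\om_\eps=\om-\eps\sum_{i}h_i(0)\,\eta_{p_i}.
\]
\end{lemma}

\begin{proof}
Two extensions of $\om$ differ by $\eps$ times a holomorphic form, so $\om_\eps$ exists and is unique. Write $\om_\eps=\om+\eps\dot\om$ away from the points $p_i$. On the $i$-th disc $\om_\eps=(h_i(w)+\eps k_i(w))dw$ with $k_i$ holomorphic. Substituting $w=z+\eps/z$ gives $\dot\om=d(h_i/z)+k_i\,dz$. Thus $\dot\om$ has polar part $-h_i(0)dz/z^2$ at $p_i$. The periods of $\dot\om$ are the derivatives of the periods of $\om_\eps$, so the class of $\dot\om$ is of type $(0,1)$. Therefore $\dot\om+\sum_i h_i(0)\eta_{p_i}$ is a holomorphic form with class of type $(0,1)$, and it vanishes.
\end{proof}

\begin{say}
{\bf Very general curves.}
For a real number $\mu$ put $\mu_+:=\max\{\mu,0\}$ and
\[
\phi(\mu):=1+\frac1g+\frac{g\,\mu_+^2}{4(g-1)^2},\qquad \psi(\mu):=\mu-2\phi(\mu).
\]
The function $\phi$ is nondecreasing and $\psi$ is concave.
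\end{say}

\begin{teo}[{\cite[Thm.~1.1]{fl}}]\label{FL}
Let $Y$ be a K3 surface with $\Pic(Y)=\Z H$, with $H$ ample, and let $C\in|H|$ be a smooth curve of genus $g$. Every semistable vector bundle $G$ on $C$ of slope $\mu\leq g-1$ satisfies
\begin{equation}\label{eqFL}
h^0(C,G)\leq\phi(\mu)\rank G .
\end{equation}
\end{teo}

\begin{say}\label{verygeneral}
We call a curve $C$ of genus $g\geq 9$ \emph{very general} if it has the following properties.
\begin{enumerate}
\item Inequality \eqref{eqFL} holds for all semistable bundles on $C$ of slope at most $g-1$.
\item $C$ has no pencil of degree at most $4$.
\item $JC$ is simple, and every smooth curve whose Jacobian is isogenous to $JC$ is isomorphic to $C$.
\end{enumerate}
These properties hold outside a countable union of proper subvarieties of $M_g$. For (2) and the simplicity of $JC$ this is classical, and the rest of (3) is the theorem of Bardelli and Pirola \cite{bp}. As for (1), fix a rank, a degree and an integer $k$. The curves carrying a semistable bundle of this rank and degree with at least $k$ sections form a constructible subset of $M_g$. It is closed by semistable reduction for bundles and semicontinuity. If $k$ violates \eqref{eqFL}, it is a proper subset by Theorem \ref{FL}.
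\end{say}

\section{The rank of a tangent vector}

\begin{say}\label{extension}
In this section we bound the rank of $\theta(\xi)$ from below. The bound is proportional to $r$ and otherwise depends only on the image $\bar\xi$ of $\xi$ in $H^1(C,T_C)$.

An element $\zeta\in H^1(C,T_C)=\Ext^1(K_C,\OO_C)$ defines an extension
\[
0\to\OO_C\to N_\zeta\to K_C\to 0 .
\]
Let $a(\zeta)$ be the smallest Harder--Narasimhan slope of $N_\zeta$. If $N_\zeta$ is semistable, then $a(\zeta)=g-1$. Otherwise $N_\zeta$ has a unique destabilizing quotient line bundle $M_\zeta$, of degree $a(\zeta)<g-1$. There is no nonzero map $K_C\to M_\zeta$, so the composition $\OO_C\to M_\zeta$ is nonzero. Let $A$ be its divisor of zeros. Then $M_\zeta=\OO_C(A)$, and the kernel of $N_\zeta\to M_\zeta$ maps isomorphically onto $K_C(-A)$. Hence
\begin{equation}\label{span}
\zeta\in\langle A\rangle:=\ker\bigl(H^1(C,T_C)\to H^1(C,T_C(A))\bigr).
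\end{equation}
Note that $\dim\langle A\rangle\leq\deg A$. In all cases $a(\zeta)$ is an integer between $0$ and $g-1$.
\end{say}

\begin{say}
Fix $(C,D,V)$ as in \ref{unitary} and $\xi\in H^1(C,T_C(-D))$. Set $N:=N_{\bar\xi}$ and $a:=a(\bar\xi)$. Choose a Dolbeault representative $\kappa$ of $\xi$ that vanishes near $D$. Let $F$ be the smooth bundle $E\oplus(K_C\otimes\hat E)$ with the holomorphic structure
\[
\bar\partial(s,\om)=(\bar\partial s+\kappa\cdot\om,\ \bar\partial\om).
\]
It fits in an exact sequence
\begin{equation}\label{F}
0\to E\to F\to K_C\otimes\hat E\to 0
\end{equation}
with coboundary map $\theta(\xi)$. The same formula on $\OO_C\oplus K_C$ defines $N$. Thus $F=V\otimes N$ on $C\setminus D$, while near $D$ the given splittings of $F$ and $N$ are holomorphic.
\end{say}

\begin{lemma}\label{slopes}
A subbundle of $F$ of rank $q$ has degree at most $q(2g-2-a)+\hat\beta$. A quotient bundle of $F$ of rank $q$ has degree at least $qa-\beta$.
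\end{lemma}

\begin{proof}
Fix a volume form $\Omega$ on $C$ with integral $1$, and a real number $b>2g-2-a$. Since $2g-2-a$ is the largest Harder--Narasimhan slope of $N$, there is a smooth Hermitian metric on $N$ whose curvature satisfies $\frac{i}{2\pi}\Theta\leq b\,\Omega\cdot\mathrm{id}$. If $N$ is stable, take the metric of constant central curvature given by the Narasimhan--Seshadri theorem \cite{donaldson}. If not, $N$ is an extension of two line bundles of degree less than $b$. Give them metrics of constant curvature and rescale one of them so that the extension form becomes small.

Tensoring with the flat metric of $V$ we get a metric on $F|_{C\setminus D}$ with the same curvature bound. Let $G\subset F$ be a subbundle of rank $q$. Curvature decreases in subbundles, so a local generator $s$ of $\det G$ satisfies
\[
-\frac{i}{2\pi}\partial\bar\partial\log|s|^2\leq qb\,\Omega\qquad\text{on }C\setminus D .
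\]
Near $p\in D$ the frames in \ref{unitary} show that every holomorphic section of $\Lambda^qF$ has norm $O(|z|^{-\hat\beta_p})$. Hence $\log|s|^2+\hat\beta_p\log|z|^2$ is bounded above. After adding a smooth function it is subharmonic on the punctured disc, so it extends subharmonically across $p$. It follows that the curvature current of $\det G$ on $C$ is at most $qb\,\Omega+\sum_p\hat\beta_p\delta_p$. Integrating gives $\deg G\leq qb+\hat\beta$, and we let $b$ tend to $2g-2-a$.

For the second statement apply the same argument to $F^*$. The largest slope of $N^*$ is $-a$, and holomorphic sections of $\Lambda^qF^*$ have norm $O(|z|^{-\beta_p})$ near $p$.
\end{proof}

\begin{teo}\label{estimate}
Assume that $C$ has property \textup{(1)} of \ref{verygeneral}. Then for any $D$, any unitary local system $V$ of rank $r$ on $C\setminus D$ and any $\xi\in H^1(C,T_C(-D))$ we have
\[
\rank\theta(\xi)\geq r\cdot\min\{\psi(a(\bar\xi)),\ \psi(g-1)\}.
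\]
\end{teo}

\begin{proof}
Let $\mu_1,\dots,\mu_{2r}$ be the Harder--Narasimhan slopes of $F$, each repeated according to the rank of its graded piece. Set $\nu_i:=\min\{\mu_i,\,2g-2-\mu_i\}$. Apply Lemma \ref{slopes} to the subbundle formed by the pieces of slope greater than $2g-2-a$, and to the quotient formed by the pieces of slope less than $a$. Adding the two inequalities we get
\begin{equation}\label{deficit}
\sum_i(a-\nu_i)_+\leq\beta+\hat\beta .
\end{equation}

Let $G$ be semistable of slope $\mu$ and set $\nu:=\min\{\mu,2g-2-\mu\}$. One of the bundles $G$ and $K_C\otimes G^*$ has slope $\nu$. Applying \eqref{eqFL} to it, and using Riemann--Roch and Serre duality, we find
\[
h^0(G)+h^1(G)\leq\bigl(2\phi(\nu)+g-1-\nu\bigr)\rank G=\bigl(g-1-\psi(\nu)\bigr)\rank G .
\]
Summing over the graded pieces of $F$ gives
\[
h^0(F)+h^1(F)\leq 2r(g-1)-\sum_i\psi(\nu_i).
\]
On the other hand, the cohomology sequence of \eqref{F} and Riemann--Roch give
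\begin{align*}
h^0(F)+h^1(F)&\geq h^0(K_C\otimes\hat E)+h^1(E)-2\rank\theta(\xi)\\
&\geq 2r(g-1)+\beta+\hat\beta-2\rank\theta(\xi).
\end{align*}
Therefore
\begin{equation}\label{twice}
2\rank\theta(\xi)\geq\beta+\hat\beta+\sum_i\psi(\nu_i).
\end{equation}

Set $m:=\min\{\psi(a),\psi(g-1)\}$. If $a\leq\nu\leq g-1$, then $\psi(\nu)\geq m$ by concavity. If $\nu<a$, then $\psi(\nu)\geq\psi(a)-(a-\nu)$ because $\phi$ is nondecreasing. So $\psi(\nu_i)\geq m-(a-\nu_i)_+$ for every $i$. By \eqref{deficit} the right hand side of \eqref{twice} is at least $2rm$.
\end{proof}

\begin{cor}\label{unstable}
Let $C$ be a very general curve of genus $g\geq 9$. If $\rank\theta(\xi)\leq r$, then $N_{\bar\xi}$ is unstable and $\deg M_{\bar\xi}\leq 4$.
\end{cor}

\begin{proof}
We have
\[
\psi(5)=3-\frac2g-\frac{25g}{2(g-1)^2},\qquad \psi(g-1)=\frac g2-3-\frac2g .
\]
Both quantities increase with $g$, and for $g=9$ they equal $1175/1152$ and $23/18$. By concavity $\psi>1$ on $[5,g-1]$. So Theorem \ref{estimate} excludes $a(\bar\xi)\geq 5$.
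\end{proof}

\section{Recovering the base curve}

\begin{say}
We now apply Corollary \ref{unstable} to the Schiffer variations of a second curve. We first do this at a single point, and then pass to Prym varieties. In the next theorem only the curves are required to be very general. The punctures and the local systems are arbitrary.
\end{say}

\begin{teo}\label{variational}
Let $C$ and $C'$ be very general curves of genera at least $9$. Let $V$ and $V'$ be nonzero unitary local systems on $C\setminus D$ and $C'\setminus D'$. If $(C,D,V)$ and $(C',D',V')$ have isomorphic infinitesimal variations, then $C\cong C'$.
\end{teo}

\begin{proof}
By symmetry we can assume that the ranks satisfy $r'\leq r$. Identify $\im\theta$ with $\im\theta'$. Let $W$ be the set of triples $(y,v,\xi)$ with
\[
y\in C'\setminus D',\quad v\in (T_yC')^{\otimes 2},\quad \xi\in H^1(C,T_C(-D)),\quad \theta(\xi)=\theta'(\xi'_v).
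\]
This is an algebraic vector bundle of rank $1+\dim\ker\theta$ over $C'\setminus D'$. In particular it is smooth and irreducible.

The vectors $\xi$ occurring in $W$ include $\ker\theta$, and their images span $\im\theta$ by \ref{schiffer}. So they span $H^1(C,T_C(-D))$. Consequently the image of the morphism
\[
\pi:W\to H^1(C,T_C),\qquad (y,v,\xi)\mapsto\bar\xi,
\]
spans $H^1(C,T_C)$.

By \eqref{rankschiffer} we have $\rank\theta(\xi)\leq r'\leq r$ on $W$. By Corollary \ref{unstable} all the bundles in the family $N_{\pi(w)}$, $w\in W$, are unstable, with destabilizing quotient of degree at most $4$. On a dense open subset $W^0$ this family has a relative Harder--Narasimhan filtration. We get a morphism
\[
W^0\to\Pic^a(C),\qquad w\mapsto M_{\pi(w)},
\]
for some $a\leq 4$. This morphism is not constant. Indeed, if it had the constant value $\OO_C(A)$, then $A$ would be the only effective divisor in its class, by property (2) of \ref{verygeneral}. By \eqref{span} the image of $\pi$ would lie in $\langle A\rangle$, which has dimension at most $4<3g-3$.

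A rational map from a smooth variety to an abelian variety is a morphism, and it is constant on affine spaces. Hence our morphism descends to a nonconstant map $C'\to\Pic^a(C)$, which induces a nonzero homomorphism $JC'\to JC$. Both Jacobians are simple, so this is an isogeny. By property (3) of \ref{verygeneral} we conclude that $C'\cong C$.
\end{proof}

\begin{say}\label{families}
Let $\HH$ and $\HH'$ be Hurwitz spaces with base genera at least $9$. The triples $(f,f',\lambda)$, where $f\in\HH$, $f'\in\HH'$ and $\lambda:P(f')\to P(f)$ is an isogeny, are parametrized by a countable union of algebraic varieties. Subdivide it into countably many smooth irreducible varieties $S$ on which both projections $S\to\HH$ and $S\to\HH'$ have constant rank. We call each $S$ a \emph{family of isogenies}, and we denote by $f_s$ and $f'_s$ the coverings corresponding to $s\in S$. We say that $S$ is \emph{dominant} if both projections are dominant. In this case they are submersions.

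There are countably many Hurwitz spaces. We call $f\in\HH$ \emph{very general} if its base curve is very general and $f$ lies outside the closure of the image of every nondominant projection $S\to\HH$ arising in this way. Thus an isogeny between the Prym varieties of two very general coverings belongs to a dominant family.
\end{say}

\begin{teo}\label{base}
Let $\HH$ and $\HH'$ be Hurwitz spaces with base genera at least $9$.
\begin{enumerate}
\item If $S$ is a dominant family of isogenies, then $f_s$ and $f'_s$ have isomorphic base curves for every $s\in S$. In particular, very general coverings with isogenous Prym varieties have isomorphic base curves.
\item The Prym map of $\HH$ is generically finite.
\end{enumerate}
\end{teo}

\begin{proof}
The isogenies identify the variations of Hodge structure $H^1(P(f_s))$ and $H^1(P(f'_s))$ over $S$. Since both projections are submersions, the local systems $V_{f_s}$ and $V_{f'_s}$ have isomorphic infinitesimal variations for every $s$. Outside countably many proper subvarieties of $S$ both base curves are very general, so they are isomorphic by Theorem \ref{variational}. Hence the genera agree and the two maps $S\to M_g$ coincide. This proves (1).

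For (2) let $f:X\to C$ be very general, and assume that the fibre of the Prym map through $f$ contains an irreducible curve $Z\ni f$. Then $Z$ is not contained in any of the excluded subvarieties, so uncountably many of its points are very general. By (1) these points are coverings $X'\to C$ of the same curve. For all of them $JX'$ is isogenous to $JC\times P(f)$. An isogeny class contains countably many principally polarized abelian varieties, so by the Torelli theorem there are countably many possibilities for $X'$. By the theorem of de Franchis each $X'$ has finitely many nonconstant maps to $C$. This is a contradiction.
\end{proof}

\section{Recovering the monodromy}

\begin{say}\label{star}
In this section we compare two coverings of the same curve with isogenous Prym varieties. The first derivative of the period map identifies the vector spaces generated by their fibres. The second derivative shows that this identification is flat.

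Let $f:X\to C$ be a covering with ramification divisor $R$. We say that $f$ \emph{satisfies $(*)$} if for general $x,y\in C$
\begin{enumerate}
\item[(a)] $h^0(X,f^*(x+y))=1$;
\item[(b)] $2\bigl(h^0(X,f^*x+R_1)-1\bigr)<\deg R_1$ for every divisor $0<R_1\leq R$.
\end{enumerate}
By Riemann--Roch, (a) means that the evaluation of $H^0(X,K_X)$ at the $2d$ points of $f^*(x+y)$ is surjective. Condition (b) is empty for \'etale coverings. By semicontinuity $(*)$ is a Zariski open condition on a Hurwitz space. We say that the Hurwitz space satisfies $(*)$ if one of its members does.
\end{say}

\begin{lemma}\label{clifford}
Assume $g\geq 4$. If $\Cliff(X)\geq 2d-1$, then $f$ satisfies $(*)$. This is the case if $\gon(X)\geq 2d+2$.
\end{lemma}

\begin{proof}
Since $K_X=f^*K_C+R$, the divisors in (a) and (b) have $h^1\geq g-2\geq 2$. So they contribute to the Clifford index as soon as $h^0\geq 2$. If (a) fails we get $\Cliff(X)\leq 2d-2$. If (b) fails we get $\Cliff(X)\leq d\leq 2d-2$. The last statement follows from the inequality $\Cliff(X)\geq\gon(X)-3$ of Coppens and Martens \cite{cm}.
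\end{proof}

The following estimate is well known; see \cite{bgn}.

\begin{lemma}\label{residue}
Let $A$ be an effective divisor on a curve $X$ and let $v$ be a meromorphic vector field, defined near the support of $A$, whose polar divisor is exactly $A$. Then the bilinear form $(\om_1,\om_2)\mapsto\sum\Res(v\,\om_1\om_2)$ on $H^0(X,K_X)$ has rank at least $\deg A-2(h^0(A)-1)$.
\end{lemma}

\begin{proof}
The same formula defines a nondegenerate form on $H^0(K_X|_A)$, which has dimension $\deg A$. By Riemann--Roch the image of $H^0(X,K_X)$ in this space has codimension $h^0(A)-1$. Restriction to a subspace of codimension $c$ lowers the rank of a form by at most $2c$.
\end{proof}

\begin{teo}\label{gassmann}
Let $\HH$ and $\HH'$ be Hurwitz spaces with base genera at least $9$, both satisfying $(*)$, and let $S$ be a dominant family of isogenies. Then for every $s\in S$ there is an isomorphism of the base curves under which $f_s$ and $f'_s$ are Gassmann equivalent.
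\end{teo}

\begin{proof}
Gassmann equivalent coverings have the same branch locus. The isomorphisms $(C_s,D_s)\cong(C'_s,D'_s)$ form a finite scheme over $S$, and Gassmann equivalence is a locally constant condition on this scheme. So the conclusion holds on a Zariski closed subset of $S$, and we are free to shrink $S$.

We can therefore assume that all the coverings $f_s$ and $f'_s$ satisfy $(*)$ and that the base curves have no automorphisms. By Theorem \ref{base} the two families of base curves are then canonically identified. By symmetry we assume $d\leq d'$. We drop the index $s$ and write $f:X\to C$ and $f':X'\to C$.

The isogeny and the identity of $H^1(C,\Q)$ give an isomorphism of variations of Hodge structure $\Phi:H^1(X,\Q)\to H^1(X',\Q)$ over $S$. Let $\Psi:H^1(X,\Q)\to H^1(X',\Q)$ be defined by
\[
\int_{X'}\Phi\gamma_1\wedge\Psi\gamma_2=\int_X\gamma_1\wedge\gamma_2 .
\]
It is also an isomorphism of variations of Hodge structure. For $u\in T_sS$ denote by $k(u)\in H^1(X,T_X)$ and $k'(u)\in H^1(X',T_{X'})$ the Kodaira--Spencer classes. Since $\Phi$ commutes with the Gauss--Manin connections, for $\om_1,\om_2\in H^0(X,K_X)$ we have
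\begin{equation}\label{first}
\langle k(u),\,\om_1\om_2\rangle=\langle k'(u),\,\Phi\om_1\cdot\Psi\om_2\rangle .
\end{equation}

\emph{Step 1: the Schiffer variations correspond.}
Let $x\in C$ be general, and choose $u_x\in T_sS$ mapping to $\xi_x\in H^1(C,T_C(-D))$. Then $k(u_x)$ is the sum of the Schiffer variations at the $d$ points of $f^{-1}(x)$. So for $u=u_x$ the left hand side of \eqref{first} is a bilinear form of rank at most $d$.

The image of $u_x$ in $H^1(C,T_C(-D'))$ induces the same deformation of $C$ as $\xi_x$. Hence it is represented by the vector field $z^{-1}\partial/\partial z$ near $x$ together with vector fields $c_q\,\partial/\partial z_q$ near the points $q\in D'$, for some constants $c_q$. The class $k'(u_x)$ is represented by the lifts of these fields to $X'$. At a point of ramification index $e$ the lift of $\partial/\partial z_q$ has a pole of order $e-1$. So the lifts have polar divisor exactly $f'^*x+R_1$, where $R_1$ is the part of the ramification divisor of $f'$ lying over the points with $c_q\neq 0$.

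If $R_1\neq 0$, then Lemma \ref{residue} and (b) show that the right hand side of \eqref{first} has rank greater than $d'\geq d$, which is impossible. Thus all the $c_q$ vanish, and $u_x$ maps to $\xi_x$ also in $H^1(C,T_C(-D'))$. By (a) the right hand side of \eqref{first} now has rank $d'$, so $d=d'$. Since $x$ is general, \eqref{first} becomes the identity
\begin{equation}\label{trace}
\tr_f(\om_1\om_2)=\tr_{f'}(\Phi\om_1\cdot\Psi\om_2)
\end{equation}
of meromorphic quadratic differentials on $C$. It holds at every point of $S$.

Fix $s$ and a coordinate disc $U\subset C\setminus(D\cup D')$. We identify the points of $U$ with their coordinates, and we number the sheets of $f$ and $f'$ over $U$. For $x\in U$, evaluation of forms at the points over $x$ gives linear maps
\[
e(x):H^0(X,K_X)\to\C^d,\qquad e'(x):H^0(X',K_{X'})\to\C^d .
\]
By (a) they are surjective, after shrinking $U$. If $(\ ,\ )$ denotes the standard bilinear form on $\C^d$, then \eqref{trace} reads
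\begin{equation}\label{local}
\bigl(e(x)\om_1,\,e(x)\om_2\bigr)=\bigl(e'(x)\Phi\om_1,\,e'(x)\Psi\om_2\bigr).
\end{equation}
Comparing the left kernels of the two sides we get $\ker e(x)=\ker e'(x)\Phi$. So there is a holomorphic map $\sigma:U\to GL_d(\C)$ such that
\begin{equation}\label{sigma}
e'(x)\Phi=\sigma(x)\,e(x),\qquad e'(x)\Psi={}^t\sigma(x)^{-1}\,e(x),
\end{equation}
the second formula being a consequence of the first and of \eqref{local}.

\emph{Step 2: $\sigma$ is constant.}
Let $y\in U$ be general. We differentiate \eqref{trace} along $u_y$. By Step 1 the first order deformations of $(C,D)$ and $(C,D')$ along $u_y$ are both isomorphic to the one described in \ref{schiffer}. The two isomorphisms agree on the underlying deformation of $C$, because $H^0(C,T_C)=0$. Hence over $C\setminus\{y\}$ the deformations of $f$ and $f'$ are simultaneously trivialized. The curves $X$ and $X'$ are deformed as in Lemma \ref{variation} at the points over $y$.

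Extend $\om_1$ and $\om_2$ as in that lemma. The maps $\Phi$ and $\Psi$ are flat and preserve types. So they carry these extensions to the extensions of $\Phi\om_1$ and $\Psi\om_2$ given by the same lemma on $X'$.

Let $B(x,y)$ be the $d\times d$ matrix whose $(i,j)$ entry is the coefficient of the form $\hat\eta$ of $X$ at the pair formed by the $i$-th point over $x$ and the $j$-th point over $y$. Define $B'(x,y)$ in the same way for $X'$. By Lemma \ref{variation}, for $x\neq y$ the derivative of $e(x)\om_i$ is $-B(x,y)e(y)\om_i$, and similarly on $X'$. Thus the derivative of \eqref{local} is
\begin{multline*}
\bigl(B\,e(y)\om_1,\,e(x)\om_2\bigr)+\bigl(e(x)\om_1,\,B\,e(y)\om_2\bigr)\\
=\bigl(B'e'(y)\Phi\om_1,\,e'(x)\Psi\om_2\bigr)+\bigl(e'(x)\Phi\om_1,\,B'e'(y)\Psi\om_2\bigr),
\end{multline*}
where $B=B(x,y)$ and $B'=B'(x,y)$.

Take $(x,y)$ general. By (a) we can choose $\om_1$ with $e(x)\om_1=0$ and with $e(y)\om_1$ arbitrary. Then the second term on each side vanishes. Since $e(x)\om_2$ is also arbitrary, \eqref{sigma} gives $B=\sigma(x)^{-1}B'\sigma(y)$. Therefore
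\[
\sigma(x)B(x,y)=B'(x,y)\sigma(y)
\]
as meromorphic functions on $U\times U$. By \eqref{polar} both $B$ and $B'$ are the sum of $(x-y)^{-2}I$ and a holomorphic matrix. So
\[
\frac{\sigma(x)-\sigma(y)}{(x-y)^2}
\]
is holomorphic on $U\times U$. This forces the derivative of $\sigma$ to vanish.

\emph{Step 3: monodromy.}
As $\sigma$ is constant, the first formula in \eqref{sigma} is a linear relation with constant coefficients among the branches of $\om$ and $\Phi\om$, regarded as multivalued forms on $C\setminus(D\cup D')$. It is preserved by analytic continuation. If a loop permutes the sheets of $f$ and $f'$ by the matrices $\Pi$ and $\Pi'$, we obtain
\[
\sigma\,\Pi\,e(x)=\Pi'\,e'(x)\Phi=\Pi'\sigma\,e(x).
\]
Since $e(x)$ is surjective, $\sigma\Pi=\Pi'\sigma$. So $\sigma$ is an isomorphism between the two permutation representations.
\end{proof}

\begin{cor}\label{iff}
Let $\HH$ and $\HH'$ be as in Theorem \ref{gassmann}, and let $f\in\HH$ and $f'\in\HH'$ be very general. Then $P(f)$ and $P(f')$ are isogenous if and only if there is an isomorphism of the base curves under which $f$ and $f'$ are Gassmann equivalent.
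\end{cor}

\begin{proof}
One implication follows from Theorem \ref{gassmann} and \ref{families}. Conversely, if the permutation representations are isomorphic over $\C$, their trace zero parts are isomorphic over $\Q$. This gives an isomorphism of rational Hodge structures $H^1(P(f),\Q)\cong H^1(P(f'),\Q)$.
\end{proof}

\begin{cor}\label{injective}
Let $\HH$ be a Hurwitz space with base genus at least $9$ which satisfies $(*)$. Assume that its members are Galois or have monodromy group $\mathfrak S_d$. If $f\in\HH$ is very general, then $f$ is the only member of $\HH$ whose Prym variety is isogenous to $P(f)$. In particular the Prym map of $\HH$ is generically injective.
\end{cor}

\begin{proof}
Let $f'\in\HH$ be any covering with $P(f')$ isogenous to $P(f)$, and let $S$ be a family containing such an isogeny. Its first projection is dominant because $f$ is very general. By Theorem \ref{base}(2) the period map of the family $P(f_s)$ has generic rank $\dim\HH$. The same then holds for the isogenous family $P(f'_s)$, so the second projection is dominant too. By Theorem \ref{gassmann} the coverings $f$ and $f'$ are Gassmann equivalent.

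In particular their monodromy actions have the same kernel, and the induced isomorphism between the monodromy groups preserves the number of fixed points. In the Galois case both actions are regular, so they are isomorphic. In the other case we get an automorphism of $\mathfrak S_d$ which maps transpositions to transpositions. It is therefore inner, and again the actions are isomorphic. Hence $f\cong f'$.
\end{proof}

\section{Simple coverings}

\begin{say}
It remains to verify $(*)$ for simple coverings. We use the theorem of Gabai and Kazez \cite{gk}: two simply branched coverings of the same degree between two given closed oriented surfaces, both surjective on fundamental groups, have the same topological type. A simple covering with $n>0$ branch points does not factor through a nontrivial \'etale covering, since $\mathfrak S_d$ is primitive. So it is surjective on fundamental groups. Hence the simple coverings with given $d$, $g$ and $n>0$ form a single Hurwitz space $\HH_{d,g,n}$.

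By Lemma \ref{clifford} it is enough to find one member of this space with large gonality. We obtain it by deforming an \'etale covering that lies on an abelian surface. The gonality is estimated by the vector bundle method of Lazarsfeld and Reider \cite{lazarsfeld,reider}.
\end{say}

\begin{lemma}\label{abelian}
For $g\geq 9$ and $d\geq 2$ there is a connected cyclic \'etale covering $Y\to C$ of degree $d$, with $C$ of genus $g$, such that $\gon(Y)\geq d(g-1)/2$.
\end{lemma}

\begin{proof}
Let $(A,L)$ be an abelian surface with a polarization of type $(1,d(g-1))$ such that $L$ generates the N\'eron--Severi group. The kernel of the polarization is isomorphic to $(\Z/d(g-1))^2$. Choose a cyclic subgroup $G$ of order $d$ in it. A cyclic subgroup is isotropic for the Weil pairing, so $L$ is the pull-back of a line bundle $L_0$ on $A/G$, with $L_0^2=2g-2$. The surface $A/G$ contains no elliptic curve, so $|L_0|$ is base point free by Reider's theorem \cite{reider}. Let $C\in|L_0|$ be a smooth curve. It has genus $g$, and its preimage $Y\in|L|$ is smooth and connected.

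Assume that $Y$ has a base point free pencil of degree $k$, given by two sections of a line bundle $M$. Let $Q$ be the kernel of the evaluation map $\OO_A^{\oplus 2}\to M$. It is a vector bundle of rank two on $A$ with $c_1(Q)=-L$, $c_2(Q)=k$ and $H^0(A,Q)=0$. If $L^2>4k$, then by Bogomolov's inequality $Q$ contains a line bundle $L_1$ with $L_1\cdot L>-L^2/2$. So $L_1$ is numerically equivalent to $mL$ for an integer $m\geq 0$. But $L_1$ admits a nonzero map to $\OO_A$, hence $L_1=\OO_A$. This contradicts $H^0(A,Q)=0$. Therefore $k\geq L^2/4=d(g-1)/2$.
\end{proof}

\begin{prop}\label{starsimple}
For $g\geq 9$, $d\geq 2$ and $n\geq 2$ even, the space $\HH_{d,g,n}$ satisfies $(*)$.
\end{prop}

\begin{proof}
Let $Y\to C$ be as in Lemma \ref{abelian} and let $\tau$ generate its Galois group. Choose $n/2$ disjoint coordinate discs $\{|z|<1\}$ in $C$. Over each of them choose a sheet of $Y$, and replace this sheet and its image under $\tau$ by the curve $w^2=z^2-t$, where $|t|<1/4$. Over $|z|>1/2$ this curve consists of the two sheets $w=\pm z\sqrt{1-t/z^2}$, so it can be glued to the rest of $Y$. We get a flat family of coverings $X_t\to C$ of degree $d$.

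For $t\neq 0$ the curve $X_t$ is smooth, and there are $n$ branch points, each with a transposition as local monodromy. The monodromy group contains a $d$-cycle and the transposition of two consecutive elements of this cycle, so it is $\mathfrak S_d$. Thus $X_t\to C$ belongs to $\HH_{d,g,n}$. The curve $X_0$ is irreducible and nodal, with normalization $Y$.

Assume that $X_t$ has a pencil of degree $k$ for a sequence of values of $t$ tending to $0$. The compactified Picard scheme of a family of integral nodal curves is proper. So $X_0$ carries a torsion free sheaf of rank one and degree $k$ with two independent sections. Pulling it back to $Y$ and dividing by torsion gives a pencil of degree at most $k$ on $Y$. Hence for small $t\neq 0$
\[
\gon(X_t)\geq\gon(Y)\geq\frac{d(g-1)}{2}\geq 4d\geq 2d+2 .
\]
The result follows from Lemma \ref{clifford}.
\end{proof}

\begin{teo}\label{simple}
Let $g\geq 9$, let $d\geq 2$ and let $n\geq 2$ be even. A very general $f\in\HH_{d,g,n}$ is the only member of $\HH_{d,g,n}$ whose Prym variety is isogenous to $P(f)$. In particular the Prym map of $\HH_{d,g,n}$ is generically injective.
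\end{teo}

\begin{proof}
Combine Proposition \ref{starsimple} with Corollary \ref{injective}.
\end{proof}

\begin{remark}
Condition $(*)$ is easy to check in two further cases, to which Corollary \ref{iff} therefore applies when $g\geq 9$.
\begin{enumerate}
\item Every Hurwitz space with $g\geq 4d+1$ satisfies $(*)$, whatever its monodromy and ramification. Indeed, taking norms shows that $\gon(X)\geq\gon(C)$, and a general curve $C$ has gonality $\lfloor(g+3)/2\rfloor\geq 2d+2$.
\item Every \'etale abelian covering with $g\geq 3$ satisfies $(*)$. Here $f_*\OO_X$ is the sum of $\OO_C$ and of nontrivial line bundles $L$ of degree $0$. Two general points $x,y$ impose independent conditions on $H^0(C,K_C\otimes L^{-1})$, so $h^0(C,L(x+y))=0$.
\end{enumerate}
In the second case Corollary \ref{injective} gives generic injectivity of the Prym map for $g\geq 9$. For cyclic groups this is contained in \cite{fs,bs}.
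\end{remark}

\end{document}
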